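\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}

\begin{document}

\title{Linear $\eps$-Nets and the Zarankiewicz Problem,\\ with Applications to Polygon Visibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the hereditary classes of set systems that have $\eps$-nets of size $O(1/\eps)$. They are the classes whose $K_{2,2}$-free incidence graphs with $n$ vertices and maximum degree $\Delta$ have $o(\Delta)\,n$ edges.
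Hence every degree-bounded class has linear $\eps$-nets, and a class has them if and only if its dual does.
For fat triangles we obtain nets of size $O(\frac1\eps(\log^*\frac1\eps)^5)$ and a superlinear lower bound.
For vertex guards in simple polygons we show that the optimal size is $\Theta(\frac1\eps\alpha(\frac1\eps))$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The Zarankiewicz Problem asks how many edges an $n$-vertex graph can have if it has no $K_{t,t}$ subgraph.
In many geometric classes of graphs the answer is $O_t(n)$. Such classes are called \emph{degree-bounded}~\cite{DM}.
Examples are the incidence graphs of points and halfspaces in $\mathbb{R}^3$, and of points and pseudo-discs~\cite{CH,KS,HMST}.
Ackerman and Keszegh~\cite{AK} investigated this property for visibility graphs. They established it for star-shaped and monotone polygons, and they used Davenport--Schinzel sequences to show that pseudo-visibility graphs can have $\Omega(n\alpha(n))$ edges without containing $K_{3,3}$. Here $\alpha$ is the inverse Ackermann function.

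An older question divides geometric families in a similar way.
A \emph{set system} consists of a finite set $V$ of \emph{points} and a finite family of subsets of $V$, called \emph{ranges}.
Given nonnegative weights on $V$, an \emph{$\eps$-net} is a set of points that meets every range carrying at least an $\eps$ fraction of the total weight.
Bounded VC-dimension guarantees nets of size $O(\frac1\eps\log\frac1\eps)$~\cite{HW}.
Size $O(1/\eps)$ suffices for halfspaces in $\mathbb{R}^3$ and for pseudo-discs~\cite{MSW,PR}, and for a long time no geometric family was known to need more.
Then Alon~\cite{Alon} proved a superlinear lower bound for lines, and Pach and Tardos~\cite{PT} did so for axis-parallel rectangles and for halfspaces in $\mathbb{R}^4$.

A class of set systems is \emph{hereditary} if it is closed under deleting points and deleting ranges.
It has \emph{linear nets} if there is a constant $C$ such that every member has an $\eps$-net of size at most $C/\eps$, for all weights and all $\eps$.
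The results above are instances of the following question.

\begin{problem}\label{prob}
Which hereditary classes of set systems have linear nets?
\end{problem}

We show that the answer is given by the Zarankiewicz Problem for graphs of bounded degree.
The \emph{incidence graph} of a set system joins each point to the ranges containing it, and the \emph{dual} system exchanges the two sides of this graph.
For a class $\HH$, let $z_\HH(\Delta)$ be the supremum of $|E(G)|/|V(G)|$ over the $K_{2,2}$-free incidence graphs $G$ of members of $\HH$ that have maximum degree at most $\Delta$.
Trivially $z_\HH(\Delta)\le\Delta/2$.

\begin{thm}\label{thm:main}
The following are equivalent for every hereditary class $\HH$ of set systems.
\begin{enumerate}
\item[(a)] $\HH$ has linear nets.
\item[(b)] The class of duals of members of $\HH$ has linear nets.
\item[(c)] $z_\HH(\Delta)=o(\Delta)$ as $\Delta\to\infty$.
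\end{enumerate}
If $z_\HH(\Delta)\le 10^{-5}\Delta$ for a single $\Delta\ge256$, then $\HH$ has nets of size $O(\Delta^7/\eps)$.
If (c) fails, then (a) fails already for uniform weights.
\end{thm}

In a degree-bounded class $z_\HH$ is bounded. So a linear Zarankiewicz bound, even for $t=2$ alone, always yields linear nets.

\begin{cor}\label{cor:db}
If the incidence graphs of a hereditary class $\HH$ are degree-bounded, then $\HH$ and its dual have linear nets.
Moreover, Minimum Hitting Set and Minimum Set Cover have polynomial-time constant-factor approximation algorithms on $\HH$.
\end{cor}

Besides the geometric examples above, this covers the systems whose incidence graphs exclude a fixed induced tree~\cite{SSS}, or all induced subdivisions of a fixed graph~\cite{KOb}. It also covers pseudo-visibility between two disjoint arcs of a closed curve~\cite[Lemma~2.2 and Corollary~3.2]{AK}.
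In the other direction, consider the points of $[\Delta]\times[2\Delta^2]$ and the lines $y=ax+b$ with $a\in[\Delta]$ and $b\in[\Delta^2]$. They give $z_\HH(\Delta)\ge\Delta/3$, so Theorem~\ref{thm:main} contains the superlinearity of nets for lines.

The proof is quantitative, and it gives new bounds for two well-studied families.
Call a triangle \emph{fat} if its angles are at least some fixed positive constant.

\begin{thm}\label{thm:fat}
Every finite weighted point set in the plane has an $\eps$-net of size $O(\frac1\eps(\log^*\frac1\eps)^5)$ with respect to fat triangles.
For arbitrarily small $\eps$ there are point sets whose $\eps$-nets have size $\Omega(\frac1\eps\alpha(\frac1\eps))$, even with respect to equilateral triangles.
\end{thm}

The previous upper bound was $O(\frac1\eps\log\log\frac1\eps)$, due to Aronov, Ezra and Sharir~\cite{AES}, and we know of no earlier superlinear lower bound.
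By Theorem~\ref{thm:main}, the dual problem of covering points by fat triangles has no linear nets either.

Two points of a closed simple polygon $P$ \emph{see} each other if the segment between them lies in $P$.
In the \emph{visibility system} of $P$, the points are the vertices of $P$, and each $p\in P$ defines the range of vertices that it sees.
King and Kirkpatrick~\cite{KK} constructed nets of size $O(\frac1\eps\log\log\frac1\eps)$ for this system. We determine the exact order of growth.

\begin{thm}\label{thm:polygon}
The visibility system of a simple polygon has an $\eps$-net of size $O(\frac1\eps\alpha(\frac1\eps))$ for all vertex weights.
For arbitrarily small $\eps$ there is a simple polygon with weighted vertices in which every point sees an $\eps$ fraction of the weight, but which needs $\Omega(\frac1\eps\alpha(\frac1\eps))$ vertex guards.
\end{thm}

Thus the linear relaxation of the vertex guard problem has an unbounded integrality gap, of inverse Ackermann order.
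This does not exclude a constant-factor algorithm, such as the one announced in~\cite{BGP}. It shows that such a ratio cannot be proved by comparison with that relaxation.

\paragraph{Related work.}
Small nets are known to follow from small union complexity~\cite{CV} and from small shallow-cell complexity~\cite{CGKS}.
These conditions are not necessary: systems with ranges of size two have linear nets, yet can have quadratically many ranges.
Keller and Smorodinsky~\cite{KS} derived Zarankiewicz bounds from a strengthening of $\eps$-nets, and Chan and Har-Peled~\cite{CH} derived them from shallow cuttings. Corollary~\ref{cor:db} goes in the opposite direction.

We use several known ideas.
Taking a small net inside each member of a maximal packing goes back to~\cite{PR,HKSS}.
Hypergraph containers were first applied to $\eps$-nets by Balogh and Solymosi~\cite{BS}.
Our geometric construction follows the double induction of Hart and Sharir~\cite{HS} and its realizations by segments, due to Wiernik and Sharir~\cite{WS} and to Shor (see~\cite[Chapter~7]{Mat}). The additional requirement here is that many segments share each point.
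The upper bound for polygons uses extremal guards in the spirit of~\cite{KK}, within a recursion of the type used in~\cite{AKNSS}.

\paragraph{Organization.}
Section~\ref{sec:tools} collects the tools.
Theorem~\ref{thm:main} and Corollary~\ref{cor:db} are proved in Section~\ref{sec:general}, and Theorems~\ref{thm:fat} and~\ref{thm:polygon} in Section~\ref{sec:geometry}.

\section{Terminology and tools}
\label{sec:tools}

A \emph{subsystem} is obtained by deleting points and ranges, so subsystems correspond to induced subgraphs of the incidence graph. Ranges may repeat.
A system is \emph{linear} if its incidence graph is $K_{2,2}$-free.
We write $\mu(S)$ for the weight of a set $S$.
It is convenient to scale the weights so that their total is $W=1/\eps$. An $\eps$-net is then a set that meets all ranges of weight at least $1$.

\begin{thm}[\cite{HW,KPW}]\label{thm:HW}
A weighted set system of VC-dimension at most $d$, where $d\ge1$, has a $\delta$-net of size $O(\frac d\delta\log\frac1\delta)$ for every $0<\delta\le1/2$.
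\end{thm}

We need the container theorem~\cite{BMS,ST} in the following form. It is \cite[Corollary~3.6]{ST}, as stated in~\cite[Section~3]{BS}, with the parameter $\tau$ there taken to be a large constant power of $\beta\eta/r^r$.

\begin{thm}\label{thm:containers}
For $r\ge2$ and $0<\beta,\eta<1/2$ there is $K=(r^r/(\beta\eta))^{O(r)}$ with the following property.
Let $\FF$ be an $r$-uniform hypergraph on $v$ vertices whose average degree is at least $K$ times the maximum number of edges through two vertices.
Then there are at most $2^{\eta v}$ vertex sets, called \emph{containers}, such that every independent set lies in a container and every container spans at most a $\beta$ fraction of the edges.
\end{thm}

The Ackermann hierarchy is given by $A_1(j)=2j$, $A_k(1)=2$ and $A_k(j)=A_{k-1}(A_k(j-1))$.
We put $\alpha(n)=\min\{k: A_k(3)\ge n\}$.
Note that $A_2(j)=2^j$, $A_k(2)=4$ and $A_{k+1}(3)=A_k(4)$.

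The vertices of a simple polygon $P$ may have angle $\pi$.
We denote by $\pi(a,b)$ the shortest path from $a$ to $b$ in $P$, and we regard every vertex of $P$ lying on it as a vertex of the path.
The following facts are standard (see~\cite{Ghosh}).
\begin{enumerate}
\item[(F1)] If $a,b,c,d$ lie on the boundary in this cyclic order, then every path in $P$ from $a$ to $c$ meets every path in $P$ from $b$ to $d$.
\item[(F2)] Shortest paths are unique, so the intersection of two of them is connected. A subpolygon cut out by diagonals contains the shortest path between any two of its points.
\item[(F3)] A point that sees $q$ and $r$ sees all of $\pi(q,r)$.
\end{enumerate}

\section{Bounds for hereditary classes}
\label{sec:general}

\subsection{An upper bound}

Call a graph with $n$ vertices \emph{$\Delta$-thick} if it is $K_{2,2}$-free, has maximum degree at most $\Delta$, and has more than $10^{-5}\Delta n$ edges.

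\begin{thm}\label{thm:upper}
Let $\Delta\ge256$ and $0<\eps\le1$.
Suppose that the incidence graph of a set system has no $\Delta$-thick induced subgraph with at most $2\Delta^2/\eps$ vertices.
Then the VC-dimension is at most some $d$ with $1\le d\le\Delta^2$. For any such $d$ and all weights, there is an $\eps$-net of size $O(d\Delta^4\log\Delta/\eps)$.
\end{thm}

To bound the VC-dimension, take a prime $p$ with $\Delta/2\le p\le\Delta$.
The points and the non-vertical lines of $\mathbb{F}_p^2$ form a $p$-regular $\Delta$-thick graph on $2p^2$ vertices.
This graph would be an induced subgraph if $p^2$ points were shattered.

The main step either hits a range or moves half of its weight into a light set.

\begin{lem}\label{lem:round}
Assume the hypothesis of Theorem~\ref{thm:upper}, and let $\mu$ have total weight $W\le1/\eps$.
There are a set $N$ of $O(d\Delta^4\log\Delta\cdot W)$ points and a set $S$ with $\mu(S)\le W/16$, such that every range $R$ with $1\le\mu(R)\le2$ meets $N$ or satisfies $\mu(R\cap S)\ge1/2$.
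\end{lem}

\begin{proof}
Put $k=\lfloor\Delta/128\rfloor\ge2$ and $\delta=1/(1000k^3)$.
We build a family $\PP$ of ranges greedily.
The \emph{depth} $h(x)$ of a point is the number of members of $\PP$ containing it, and $S$ is the current set of points of depth at least $k$.
As long as some range $R$ satisfies
\[
1\le\mu(R)\le2,\qquad \mu(R\cap S)<1/2,\qquad \mu(R\cap R')\le\delta\ \text{ for all }R'\in\PP,
\]
we add it to $\PP$.
Each step increases $\sum_x\mu(x)\min\{h(x),k\}$ by more than $1/2$. Hence $|\PP|\le2kW$ at the end.

Let $N$ be the union, over all $R'\in\PP$, of a $(\delta/2)$-net for the weights restricted to $R'$.
By Theorem~\ref{thm:HW} it has the stated size.
It meets every range $R$ with $\mu(R\cap R')>\delta$ for some $R'\in\PP$.
Since the process has stopped, it only remains to prove that $\mu(S)\le W/16$.

Suppose otherwise.
We have $\sum_x\mu(x)h(x)\le2|\PP|\le4kW$, so the points of depth more than $128k$ have total weight at most $W/32$.
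Thus $S'=\{x:k\le h(x)\le128k\}$ has weight at least $W/32$.
Every $x\in S'$ lies in two members of $\PP$, so $\mu(x)\le\delta$.
Sample each $x\in S'$ independently with probability $k\mu(x)$.
Discard every member of $\PP$ that contains more than $128k$ sampled points, or that shares two sampled points with another member.
The sampled points and the remaining members induce a $K_{2,2}$-free graph $G$ of maximum degree at most $\Delta$.

Fix $R\in\PP$ and $x\in R\cap S'$, and condition on $x$ being sampled.
The expected number of other sampled points in $R$ is at most $2k$. So $R$ is too large with probability at most $1/64$.
Now consider the pairs of sampled points that $R$ shares with another member.
The expected number of such pairs containing $x$ is at most $h(x)\cdot k\delta\le128k^2\delta$.
The expected number of the other pairs is at most
\[
\sum_{R'\ne R}\bigl(k\mu(R\cap R'\cap S')\bigr)^2\le k^2\delta\sum_{y\in R\cap S'}\mu(y)h(y)\le256k^3\delta .
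\]
These three bounds sum to less than $1/2$, so $R$ remains with probability at least $1/2$.

Consequently $\mathbb{E}|E(G)|\ge\frac12k^2\mu(S')\ge k^2W/64$, while $\mathbb{E}|V(G)|\le3kW$.
In some outcome $|E(G)|>\frac k{200}|V(G)|\ge10^{-5}\Delta|V(G)|$.
After deleting its isolated vertices, $G$ is $\Delta$-thick and has at most $(\Delta+1)|\PP|\le2\Delta^2W$ vertices. This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $\mu$ have total weight $W\le1/\eps$. We must hit the ranges of weight at least $1$.
For each $j\ge0$ with $2^j\le W$, apply Lemma~\ref{lem:round} to $2^{-j}\mu$. This gives sets $N_j$ and $S_j$ with $\mu(S_j)\le W/16$ and $\sum_j|N_j|=O(d\Delta^4\log\Delta\cdot W)$.
A range $R$ with $2^j\le\mu(R)<2^{j+1}$ that avoids $N_j$ has $\mu(R\cap S_j)\ge2^{j-1}$.
Define new weights by
\[
\mu'(x)=\sum_{j:\,x\in S_j}2^{1-j}\mu(x).
\]
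Their total is at most $W/4$, and every range that we still have to hit has $\mu'(R)\ge1$.
Repeat with $\mu'$ until the total weight is less than $1$.
The bounds on the numbers of chosen points form a geometric series.
\end{proof}

\subsection{A lower bound}

We first show that a nearly regular linear system of large degree has a subsystem without small nets.

\begin{lem}\label{lem:gap}
For every integer $k\ge1$ and every $\Lambda\ge1$ there is $D_0=D_0(k,\Lambda)$, with $D_0(k,1)=2^{O(k^3)}$, such that the following holds.
Consider a linear system with $N\ge1$ points and $M$ ranges, all of size $L=4k$.
Suppose that every point lies in at most $D$ ranges, where $D\ge D_0$, and that $LM\ge DN/\Lambda$.
Then there is a set $V'$ of points such that more than $N/(8\Lambda)$ points of $V'$ are needed to hit all ranges that have exactly $k$ points in $V'$.
\end{lem}

\begin{proof}
Define an $L$-uniform hypergraph $\FF$ on $V\times\{0,1\}$.
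For every range $R$ and every $k$-subset $B\subseteq R$, it has the edge $(B\times\{1\})\cup((R\setminus B)\times\{0\})$.
There are $\binom LkM$ edges, and the average degree is at least $\binom Lk D/(2\Lambda)$.
By linearity, two vertices lie in at most $\binom Lk$ edges.
For large $D_0$ we may therefore apply Theorem~\ref{thm:containers} with $\beta=2^{-L}/7$ and $\eta=1/(400\Lambda L)$.
We get at most $2^{N/(200\Lambda L)}$ containers, each spanning fewer than $M/7$ edges.
For a container $Q$ write $Q_i=\{x:(x,i)\in Q\}$.
Some point lies in at least $D/\Lambda$ ranges, so $N\ge D/\Lambda$ by linearity. We may thus also assume $N>200\Lambda L$.

Choose $V'\subseteq V$ uniformly at random.
A fixed container satisfies $V\setminus V'\subseteq Q_0$ with probability $2^{-|V\setminus Q_0|}$.
By the union bound, the following holds with probability more than $1/2$:
\begin{equation}\label{eq:Q0}
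\text{every container with } V\setminus V'\subseteq Q_0 \text{ has } |V\setminus Q_0|\le\frac N{100\Lambda L}.
\end{equation}
By symmetry, with probability at least $1/2$ the points of $V'$ carry at least half of the $LM$ incidences.
Fix $V'$ with both properties.

Suppose that $Z\subseteq V'$ hits all ranges with exactly $k$ points in $V'$, and that $|Z|\le N/(8\Lambda)$.
Then $((V'\setminus Z)\times\{1\})\cup((V\setminus V')\times\{0\})$ is independent in $\FF$, so it lies in a container $Q$.
By~\eqref{eq:Q0}, at most $DN/(100\Lambda L)\le M/100$ ranges have a point outside $Q_0$.
The set $Z$ carries at most $DN/(8\Lambda)\le LM/8$ incidences. Hence $Q_1\supseteq V'\setminus Z$ carries at least $3LM/8$, and so at least $M/6$ ranges have $k=L/4$ or more points in $Q_1$.
Each of these ranges that lies inside $Q_0$ gives an edge spanned by $Q$.
That makes at least $M/6-M/100>M/7$ edges, a contradiction.
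\end{proof}

\begin{lem}\label{lem:uniform}
Fix $0<\gamma\le1$ and $L\ge2$, and let $\Delta$ be sufficiently large.
Consider a nonempty linear system whose incidence graph has $v$ vertices, maximum degree at most $\Delta$, and at least $\gamma\Delta v$ edges.
It has a subsystem with $N\ge1$ points and $M$ ranges, all of size $L$, in which every point lies in at most $D$ ranges and $LM\ge\gamma^2DN/20$. Here $D\to\infty$ as $\Delta\to\infty$.
\end{lem}

\begin{proof}
Keep only the ranges of size at least $\gamma\Delta/2$. There are $m\ge\gamma v/2$ of them.
Sample each point independently with probability $L/\Delta$.
A range $R$ receives exactly $L$ sampled points with some probability $q_R\ge q$, where $q>0$ depends only on $\gamma$ and $L$.
When this happens, \emph{accept} $R$ independently with probability $q/q_R$.
Thus every range is accepted with probability $q$.

Condition on a point $x$ being sampled.
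Each $R\ni x$ is then accepted with probability $q\Delta/|R|\le2q/\gamma$. These events are independent, because the ranges through $x$ have no other common point.
Put $D=4q\Delta/\gamma$.
By Chernoff's bound, $x$ lies in more than $D$ accepted ranges with probability $e^{-\Omega(\Delta)}$.
Discard all accepted ranges that contain such a point.
The expected number of discarded ranges is at most $v\Delta e^{-\Omega(\Delta)}\le qm/2$.

The number $M$ of remaining ranges and the number $N$ of sampled points satisfy $\mathbb{E}M\ge q\gamma v/4$ and $\mathbb{E}N\le Lv/\Delta$.
So in some outcome $LM>(q\gamma\Delta/5)N=\gamma^2DN/20$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $z_\HH(\Delta)\le10^{-5}\Delta$, then no member of $\HH$ has a $\Delta$-thick subsystem. Theorem~\ref{thm:upper} gives nets of size $O(\Delta^7/\eps)$. In particular (c) implies (a).

If (c) fails, then there is $\gamma>0$ such that $\HH$ contains systems as in Lemma~\ref{lem:uniform} for arbitrarily large $\Delta$.
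Fix $k$, and apply Lemmas~\ref{lem:uniform} and~\ref{lem:gap} with $L=4k$ and $\Lambda=20/\gamma^2$.
We obtain a member of $\HH$ on a set $V'$ whose ranges have size $k$ and cannot be hit by $|V'|/(8\Lambda)$ points.
For uniform weights and $\eps=k/|V'|$, every $\eps$-net has size more than $k/(8\Lambda\eps)$.
Since $\Lambda$ does not depend on $k$, (a) fails.

So (a) and (c) are equivalent. A system and its dual have the same incidence graph, so (b) and (c) are equivalent too.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:db}]
The function $z_\HH$ is bounded, so Theorem~\ref{thm:main} applies.
For the algorithm, solve the linear relaxation of the hitting set problem. It gives weights of total at most the optimum, such that every range has weight at least $1$.
Then follow the proof of Theorem~\ref{thm:upper}.
The greedy process takes polynomial time, and the nets inside the members of $\PP$ have constant size, so they can be found by exhaustive search.
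Set cover is the hitting set problem for the dual.
\end{proof}

\section{Bounds for fat triangles and polygon visibility}
\label{sec:geometry}

\subsection{An upper bound for fat triangles}

The union of $m$ fat triangles has complexity $O(m\log^*m)$~\cite{ABES}.
By the Clarkson--Shor technique~\cite{CS}, their arrangement therefore has $O(m\log^*m)$ cells covered by exactly two triangles.

Suppose that some points and fat triangles form a $\Delta$-thick incidence graph on $n$ vertices, where $\Delta$ exceeds a large constant.
After enlarging the triangles slightly, we may assume general position.
At least $10^{-5}n/2$ of the points have degree at least $10^{-5}\Delta/2$.
Keep each triangle independently with probability $1/\Delta$.
Each of these points then lies in exactly two kept triangles with probability $\Omega(1)$.
Different points lie in different pairs of triangles, and hence in different cells.
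Taking expectations gives $n=O((n/\Delta)\log^*n)$, that is, $\Delta=O(\log^*n)$.

So the hypothesis of Theorem~\ref{thm:upper} holds with $\Delta=O(\log^*\frac1\eps)$.
Triangles have bounded VC-dimension, and the upper bound in Theorem~\ref{thm:fat} follows.

\subsection{A lower bound for triangles and polygons}

A \emph{configuration} consists of finitely many \emph{peaks} and \emph{sources}, which are points with distinct $x$-coordinates, together with finitely many \emph{beams}.
A beam is a non-vertical segment whose left endpoint is a source. The $x$-coordinate of its right endpoint is not that of a peak or a source.
A peak \emph{belongs} to a beam if it lies vertically above it.
In an \emph{$(L,T)$-configuration} we require the following.
\begin{enumerate}
\item[(C1)] Exactly $L$ peaks belong to each beam. All other peaks and sources in its $x$-range, except its own source, lie strictly below it.
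\item[(C2)] The slopes from the source of a beam to its peaks increase strictly from left to right.
\item[(C3)] Every peak belongs to exactly $T$ beams. Two beams share at most one peak, and they share none if they have the same source.
\end{enumerate}
These conditions survive small perturbations, translations, positive scalings and vertical shears.
Fix $T\ge2$, and define
\[
f_0(m)=1,\qquad f_L(0)=T,\qquad f_L(m)=f_L(m-1)\cdot f_{L-1}(f_L(m-1))\qquad(L,m\ge1).
\]

\begin{lem}\label{lem:config}
Let $L\ge0$ and $m\ge1$, and let $J_1<\dots<J_m$ be disjoint nonempty bounded open intervals.
There is an $(L,T)$-configuration with $f_L(m)$ sources in which every source has $m$ beams, one with slope in each $J_i$.
Moreover, any two of its peaks and sources span a line of slope less than $\sup J_m$.
\end{lem}

\begin{proof}
For $L=0$ take a single source. For $L\ge1$ we use induction on $L$, and for fixed $L$ on $m$.
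After a shear we may assume that $0\in J_m$.
If $m>1$, let $\CC$ be the configuration for $L$ and $J_1,\dots,J_{m-1}$. If $m=1$, let $\CC$ consist of $T$ sources on a line of negative slope.
In both cases any two peaks or sources of $\CC$ span a negative slope, and the number $f=f_L(m-1)$ of sources is divisible by $T$.

\emph{New peaks.}
Translate $\CC$ above the $x$-axis. Let its sources be $s_1,\dots,s_f$ from left to right, with heights $y_1>\dots>y_f>0$.
Divide them into $g=f/T$ groups of $T$ consecutive sources, and let $r(i)$ be the group of $s_i$.
Choose $t_0>\dots>t_g>0$ so that the heights in group $r$ lie in $(t_r,t_{r-1})$.
For a large number $E$, let $\ell_r$ be the line $y=t_r+x/(Et_r)$.
The lower envelope of these lines has the vertices
\[
c_r=\ell_{r-1}\cap\ell_r=(Et_{r-1}t_r,\ t_{r-1}+t_r),\qquad 1\le r\le g.
\]
The slope of the line through $(0,y_i)$ and $c_{r(i)}$ lies strictly between the slopes of $\ell_{r(i)-1}$ and $\ell_{r(i)}$.
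So this line passes strictly above the other points $c_r$, and these slopes are positive and increase with $i$.
Dividing all $x$-coordinates by $E$ shows that, for large $E$, the same holds for the lines through $s_i$ and $c_{r(i)}$. Denote their slopes by $\sigma_1<\dots<\sigma_f$.
For large $E$ we also have that the points $c_r$ lie to the right of all of $\CC$, and that every slope spanned by some $c_r$ and another of our points lies in $J_m$.

Choose disjoint open intervals $J'_i\subseteq J_m\cap(0,\infty)$ around the $\sigma_i$.
Take them so short that, for any $\sigma'_i\in J'_i$, we can move each $s_i$ vertically onto the line of slope $\sigma'_i$ through $c_{r(i)}$ without losing any of the properties of $\CC$ or of the points $c_r$ listed so far.

\emph{Substitution.}
By induction there is an $(L-1,T)$-configuration $\DD$ for $J'_1,\dots,J'_f$.
Consider a source $s$ of $\DD$, whose beams have slopes $\sigma'_1,\dots,\sigma'_f$.
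Replace $s$ by a tiny copy of $\CC\cup\{c_1,\dots,c_g\}$, with the sources moved according to these slopes.
Replace the $i$th beam of $s$ by the segment of slope $\sigma'_i-\theta$ that starts at the copy of $s_i$ and ends at the same $x$-coordinate as before. Here $\theta>0$ is chosen last and is sufficiently small.
Do this for every source of $\DD$, and declare the copies of the points $c_r$ to be peaks.

Within its copy, the new beam passes just below $c_{r(i)}$ and above the other points $c_r$. Its slope is positive, so it also passes above the points of $\CC$ to the right of $s_i$.
It is close to the old beam. Hence it keeps its $L-1$ old peaks, and it passes above the other peaks of $\DD$ and the other copies in its $x$-range.
The slope from $s_i$ to $c_{r(i)}$ is $\sigma'_i$. The slopes to the old peaks are close to their former values, which exceed $\sigma'_i$.
A beam of a copy of $\CC$ has only points of that copy in its $x$-range.
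This proves (C1) and (C2).

Each new peak belongs to $T$ beams. These had a common source in $\DD$, so they share no other peak.
A new beam shares no peak with a beam of a copy of $\CC$.
This proves (C3).
Slopes between points in the same copy are less than $\sup J_m$. All other slopes are close to slopes spanned in $\DD$, which are less than $\sup J'_f\le\sup J_m$.
Finally, there are $f\cdot f_{L-1}(f)$ sources.
\end{proof}

We claim that $f_L(m)+T\le A_{2L+2}(m+T)$. This is clear if $L=0$ or $m=0$.
Otherwise put $f=f_L(m-1)$ and $y=A_{2L+2}(m-1+T)$. By induction $y\ge f+T\ge4$, and
\[
f_L(m)+T\le f\cdot(f_{L-1}(f)+T)\le yA_{2L}(y)\le A_{2L}(2y)\le A_{2L+1}(y)=A_{2L+2}(m+T).
\]

\begin{proof}[Proof of the lower bounds in Theorems~\ref{thm:fat} and~\ref{thm:polygon}]
Given $k$, put $L=4k$ and choose $T=2^{O(k^3)}$ with $T\ge\max\{L^2,D_0(k,1)\}$.
Lemma~\ref{lem:config} with $m=1$ gives $M=f_L(1)$ beams with distinct sources, and $N=LM/T\le M$ peaks.
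By (C3) they form a linear system, and $N\ge T$.
Take $K=O(k)$ with $K\ge2L+3$ and $A_K(3)\ge T+1$. Then
\[
M\le A_{K-1}(A_K(3))=A_{K+1}(3),
\]
so $\alpha(M)=O(k)$.
Apply Lemma~\ref{lem:gap} with $\Lambda=1$, and delete the other peaks, beams and sources.
We are left with a set $U$ of at most $N$ peaks and with beams having exactly $k$ peaks each. Conditions (C1) and (C2) hold with $k$ in place of $L$, and more than $N/8$ peaks are needed to hit all the beams.

\emph{Triangles.}
Compress the plane vertically by a large factor, and erect an equilateral triangle on top of each beam.
Each triangle contains exactly the peaks that belong to its beam.
For uniform weights on $U$ and $\eps=k/|U|$, every $\eps$-net has size more than $k/(8\eps)$.
Also $\alpha(1/\eps)=O(k)$, and $\eps\to0$ as $k\to\infty$.

\emph{Polygons.}
Perturb the peaks and sources so that no three are collinear.
Insert a point far below between every two that are consecutive in the $x$-order, and also before the first and after the last.
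Joining all these points from left to right gives a zigzag.
Join its two ends to a point $o$ so high that the resulting polygon is star-shaped from $o$.

For each source $s$, let $K_s$ be the cone with apex $s$ that is bounded below by its beam and above by a ray passing just over its last peak.
Raise the zigzag vertex at $s$ very slightly, so that $s$ is now just outside the polygon.
The edge that descends to the right from the raised vertex cuts a tiny triangle from $K_s$.
Attach these triangles to the polygon, and call the result $P$.

The vertex $s$ of $P$ sees only points of $K_s$.
By (C1) and (C2), the segment from $s$ to any of its $k$ peaks passes above all the zigzag vertices in between. So $s$ sees these peaks.
Every point of the tiny triangle sees them as well, since its segments to them lie in $K_s$ and are close to those from $s$.
Outside its triangle, $s$ sees no other vertex.
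Indeed, the other vertices of the zigzag and of the triangles that lie between $s$ and its last peak are below the beam. Beyond that peak the view is blocked, except for a thin wedge that contains no vertex.

Give weight $1$ to $o$ and weight $1/k$ to each peak.
Every point of $P$ sees weight at least $1$, and the total weight is $W=1+|U|/k\le2N/k$.
In a set of vertex guards, a vertex of a tiny triangle sees only one source and can be replaced by one of its peaks.
Hence more than $N/8\ge kW/16$ guards are needed.
With $\eps=1/W$ we again have $\alpha(1/\eps)=O(k)$ and $\eps\to0$.
\end{proof}

\subsection{An upper bound for polygons}

Let $P$ be a simple polygon with vertex set $V$.
The \emph{blocks} of a set $X\subseteq V$ are the maximal cyclic intervals of $V\setminus X$. The \emph{ends} of a block are the two adjacent elements of $X$.
A point $p\in P$ \emph{meets} a set of vertices if it sees one of them.
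The \emph{gaps} of $p$ are the maximal cyclic intervals of vertices that $p$ does not see.
By (F1), a path between two different gaps contains a point seen by $p$. Together with (F3), this gives the following.
\begin{enumerate}
\item[(F4)] If $x$ and $z$ lie in different gaps, then $\pi(x,z)$ visits first vertices in the gap of $x$, then vertices seen by $p$ (possibly none), and then vertices in the gap of $z$.
\end{enumerate}

\begin{lem}\label{lem:rainbow}
No triangle of a triangulation of $P$ has its vertices in three different gaps of $p$.
\end{lem}

\begin{proof}
Suppose that $xyz$ does. Then $p$ is outside this triangle, say behind $yz$, and it sees a point in the relative interior of each of $xy$ and $xz$.
The two lines of sight cross $yz$ at points $r_1$ and $r_2$, and the segment $px$ crosses $yz$ between them.
The triangle $pr_1r_2$ has its boundary in $P$, so it lies in $P$.
Hence $p$ sees $x$, a contradiction.
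\end{proof}

\begin{lem}\label{lem:door}
Let $ab$ be a diagonal. Let $I$ be the set of vertices on one side of it, ordered from $a$ to $b$, and let $\{a,b\}\subseteq X\subseteq I$.
There is a set $S\supseteq X$ of at most $5|X|$ vertices such that the following holds for every point $p$ that meets $V\setminus I$ but not $S$.
\begin{enumerate}
\item[(i)] If $p$ meets a block $B\subseteq I$ with ends $x<y$ and also an earlier block in $I$, then $p$ sees no vertex of $\pi(y,a)$. The same holds for the reversed order of $I$.
\item[(ii)] The point $p$ meets at most three blocks in $I$.
\end{enumerate}
\end{lem}

\begin{proof}
For each block in $I$ with ends $x<y$, take the first edge of $\pi(y,a)$ that arrives at a vertex $\le x$, and the first edge of $\pi(x,b)$ that arrives at a vertex $\ge y$.
Let $S$ consist of $X$ and the endpoints of these edges.

(i) The vertices of $\pi(y,a)$ lie in $I$.
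Within $I$, the gap of $y$ lies after $x$ and the gap of $a$ lies before $x$.
The chosen edge goes from some $s>x$ to some $t\le x$, and $p$ sees neither of them.
By (F4), $s$ is in the gap of $y$, $t$ is in the gap of $a$, and the path has no visible vertex.

(ii) Suppose that $p$ meets four blocks in $I$, and let $B$ and $B'$ be the second and third blocks that it meets.
Let $y$ be the right end of $B$ and $x'$ the left end of $B'$.
Then $y\le x'$, and both lie in one gap $G$. The gaps $G_a\ni a$, $G$ and $G_b\ni b$ are distinct.
By (i) and (F4), $\pi(y,a)$ has an edge $st$ with $s\in G$ and $t\in G_a$. Likewise, $\pi(x',b)$ has an edge $s't'$ with $s'\in G$ and $t'\in G_b$. Both edges are diagonals.

We claim that $s\le s'$.
Otherwise the two diagonals cross, and by (F2) their crossing point is the only common point of the two paths.
Then $y$ is on the same side of $s't'$ as $s$, and $x'$ is on the same side of $st$ as $s'$.
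So $s'<y<x'<s$. By (F1) the subpaths from $y$ to $s$ and from $x'$ to $s'$ intersect, which is impossible.

Thus $ab$, $ts$ and $s't'$ cut out a polygon whose vertices all lie in $G_a\cup G\cup G_b$. Exactly one of its sides joins $G_a$ to $G$.
Take a triangulation of $P$ that contains the three diagonals.
By parity, some triangle inside this polygon has exactly one side joining $G_a$ to $G$. Its third vertex is in $G_b$, which contradicts Lemma~\ref{lem:rainbow}.
\end{proof}

We next decompose the polygon. Fix a triangulation, a set $X$ of $m\ge1$ vertices, and a number $s$ with $0<s<m$.
Assign each element of $X$ to a triangle containing it, and root the dual tree.
Repeatedly mark a lowest triangle whose remaining subtree has more than $s$ assigned elements, and cut off that subtree.
Then mark also the branching nodes of the subtree spanned by the marked triangles.
We obtain $h$ marked triangles, with $1\le h\le2m/s$. Let $Y$ be the set of their vertices.

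Each component of unmarked triangles forms a polygon, which we call a \emph{cell}. There are at most $3h$ cells.
A cell is bounded by one or two diagonals, its \emph{doors}, and by as many \emph{arcs} of the boundary of $P$.
It contains at most $s$ elements of $X\setminus Y$ and at most four elements of $Y$, namely the endpoints of its doors.
Every block of $Y$ is the set of interior vertices of one arc.

Suppose that $p$ does not meet $Y$.
It sees the vertices of a triangle containing it, so it lies in a cell and meets that cell.
Moreover, the cells that $p$ meets lie along a path of the dual tree.
Otherwise some marked triangle would have a visible vertex behind each of its sides, contrary to Lemma~\ref{lem:rainbow}.

\begin{lem}\label{lem:through}
Let $R$ be a cell with two doors, and let $F$ be an arc of $R$ that runs from an endpoint $a$ of the first door to the second door.
Suppose that $p$ does not meet $Y$, lies behind the first door, sees a vertex behind the second door, and meets $F$.
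Let $t$ be the last vertex of $F$ that $p$ sees.
Then $t\in\pi(a,y)$ for every vertex $y$ of $F$ after $t$.
\end{lem}

\begin{proof}
Some ray from $p$ reaches the second door inside $P$. Rotate it about $p$ towards $t$ for as long as it keeps this property.
All the rays in between reach the first door, since the visible part of that door is a segment by (F3).

Suppose that the rotation stops before the ray reaches $t$.
The endpoints of the doors are not visible, so the last ray is touched between the doors by the boundary of $R$, from the side facing $t$.
Let $w$ be the first vertex at which this happens.
The part of the ray from the first door to $w$ cuts off a polygon from $R$ on that side. This polygon contains the line of sight from the first door to $t$, and it avoids the second door.
Its boundary therefore follows $F$ from $a$ through $t$ to $w$.
So $w$ is a visible vertex of $F$ after $t$, a contradiction.

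Hence some segment in $R$ joins the two doors and passes through $t$.
By (F1), applied in $R$, the path $\pi(a,y)$ meets both closed parts into which $t$ divides this segment.
By (F2) it contains $t$.
\end{proof}

\begin{prop}\label{prop:recursion}
There is a constant $C$ such that the following holds for all $k,j\ge1$, every simple polygon, and every set $X$ of $m\le72A_k(j)$ of its vertices.
Some set of at most $Cjm$ vertices is met by every point that meets at least $6k+1$ blocks of $X$.
\end{prop}

\begin{proof}
We may assume $m\ge1$. For $k=1$, decompose with $s=1/2$. Then $X\subseteq Y$ and $|Y|\le12m$.
Take $Y$, together with the sets given by Lemma~\ref{lem:door} for both sides $I$ of every door, with $Y\cap I$ in the role of $X$.
These are $O(m^2)=O(jm)$ vertices.
A point that meets seven blocks of $X$ but not $Y$ meets at least two cells. Some door then has visible vertices on both sides and four met blocks on one side, so Lemma~\ref{lem:door}(ii) applies.
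The case $j=1$ follows from the case $k=1$, since $A_k(1)=A_1(1)$.

Let $k,j\ge2$, and use induction on $k$ and then on $j$.
Put $u=A_k(j-1)\ge2(j-1)$. We may assume that $m>72u$.
Decompose with $s=72u-4$. Then both $|Y|$ and the number of cells are at most $m/(6u)$.
For a cell $R$ put $X_R=(X\cup Y)\cap R$. We have $|X_R|\le72A_k(j-1)$ and $\sum_R|X_R|\le m+2m/(3u)$.
We choose the following vertices.
\begin{enumerate}
\item The set $Y$, and the set given by induction for $Y$ with parameters $(k-1,u)$. This is allowed because $|Y|\le m\le72A_{k-1}(u)$. It takes at most $m+Cm/6$ vertices.
\item For each cell $R$, the set given by induction for $X_R$ in the polygon $R$, with parameters $(k,j-1)$. This takes at most $C(j-1)m+Cm/3$ vertices.
\item For each cell $R$ and each of its doors, the set given by Lemma~\ref{lem:door} for $X_R$. This takes at most $20m$ vertices.
\end{enumerate}
The total is at most $Cjm$ if $C\ge42$.

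Suppose that $p$ sees none of these vertices and meets at least $6k+1$ blocks of $X$. Then it meets at least as many blocks of $X\cup Y$, which we call \emph{small blocks}.
If $p$ meets only one cell, then it lies in that cell, which contradicts item~2.

So $p$ meets several cells, and each of them has a visible vertex behind one of its doors.
By Lemma~\ref{lem:door}(ii), $p$ meets at most three small blocks in each cell.
Set aside the cell containing $p$, and the first and last cells that $p$ meets along the path.
Lemma~\ref{lem:through} applies to every met arc $F$ of any other cell.
If $p$ met two small blocks in $F$, let $y$ be the far end of the last one. Then $\pi(y,a)$ would contain the visible vertex $t$, contrary to Lemma~\ref{lem:door}(i).

So outside three cells, each block of $Y$ contains at most one small block met by $p$.
Hence $p$ meets at least $6k+1-3\cdot2=6(k-1)+1$ blocks of $Y$. This contradicts item~1.
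\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:polygon}]
Scale the total weight to $W=1/\eps$. Put $\kappa=\max\{3,\alpha(W)\}$ and $k=\kappa+1$.
By a sweep along the boundary, choose a set $X$ of at most $(6k+1)W+1$ vertices whose blocks have weight at most $1/(6k+1)$.
A point that sees weight at least $1$ meets $X$ or meets at least $6k+1$ of its blocks.
Since
\[
A_k(3)=A_{\kappa-1}(A_\kappa(3))\ge2^{A_\kappa(3)}\ge A_\kappa(3)^2\ge\kappa W,
\]
we have $|X|\le72A_k(3)$.
So $X$, together with the set given by Proposition~\ref{prop:recursion} for $j=3$, is an $\eps$-net of size $O(|X|)=O(W\alpha(W))$.
\end{proof}

\paragraph{Remarks.}
Condition (c) of Theorem~\ref{thm:main} cannot be replaced by degree-boundedness.
Pyber, R\"odl and Szemer\'edi~\cite{PRS} constructed graphs of unbounded average degree with no $3$-regular subgraph. By~\cite{KOa}, these have bipartite $K_{2,2}$-free subgraphs of unbounded average degree.
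The hereditary class $\HH$ generated by those subgraphs is not degree-bounded.
However, a graph of maximum degree $\Delta$ with no $3$-regular subgraph has average degree $O(\log\Delta)$~\cite{PRS}. So $z_\HH(\Delta)=O(\log\Delta)$, and $\HH$ has linear nets.

We have not determined the best dependence on $\Delta$ in Theorem~\ref{thm:upper}, and a gap between $\alpha$ and $\log^*$ remains for fat triangles.
Our results concern the number of points in a net. We leave open whether Corollary~\ref{cor:db} extends to hitting sets of minimum cost.

\begin{thebibliography}{99}
\footnotesize

\bibitem{AK} E. Ackerman and B. Keszegh. The Zarankiewicz problem for polygon visibility graphs. arXiv:2503.09115, 2025.

\bibitem{Alon} N. Alon. A non-linear lower bound for planar epsilon-nets. \emph{Discrete Comput. Geom.} 47 (2012).

\bibitem{AKNSS} N. Alon, H. Kaplan, G. Nivasch, M. Sharir and S. Smorodinsky. Weak $\eps$-nets and interval chains. \emph{J. ACM} 55 (2008).

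\bibitem{ABES} B. Aronov, M. de Berg, E. Ezra and M. Sharir. Improved bounds for the union of locally fat objects in the plane. \emph{SIAM J. Comput.} 43 (2014).

\bibitem{AES} B. Aronov, E. Ezra and M. Sharir. Small-size $\eps$-nets for axis-parallel rectangles and boxes. \emph{SIAM J. Comput.} 39 (2010).

\bibitem{BMS} J. Balogh, R. Morris and W. Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.} 28 (2015).

\bibitem{BS} J. Balogh and J. Solymosi. On the number of points in general position in the plane. \emph{Discrete Analysis} 2018:16.

\bibitem{BGP} P. Bhattacharya, S. K. Ghosh and S. P. Pal. Constant approximation algorithms for guarding simple polygons using vertex guards. arXiv:1712.05492.

\bibitem{CGKS} T. M. Chan, E. Grant, J. K\"onemann and M. Sharpe. Weighted capacitated, priority, and geometric set cover via improved quasi-uniform sampling. \emph{Proc. SODA}, 2012.

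\bibitem{CH} T. M. Chan and S. Har-Peled. On the number of incidences when avoiding an induced biclique in geometric settings. \emph{Proc. SODA}, 2023.

\bibitem{CS} K. L. Clarkson and P. W. Shor.Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.} 4 (1989).

\bibitem{CV} K. L. Clarkson and K. Varadarajan. Improved approximation algorithms for geometric set cover. \emph{Discrete Comput. Geom.} 37 (2007).

\bibitem{DM} X. Du and R. McCarty. A survey of degree-boundedness. \emph{European J. Combin.} (2024), 104092.

\bibitem{Ghosh} S. K. Ghosh. \emph{Visibility Algorithms in the Plane}. Cambridge University Press, 2007.

\bibitem{HKSS} S. Har-Peled, H. Kaplan, M. Sharir and S. Smorodinsky. Epsilon-nets for halfspaces revisited. arXiv:1410.3154.

\bibitem{HS} S. Hart and M. Sharir. Nonlinearity of Davenport--Schinzel sequences and of generalized path compression schemes. \emph{Combinatorica} 6 (1986).

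\bibitem{HW} D. Haussler and E. Welzl. $\eps$-nets and simplex range queries. \emph{Discrete Comput. Geom.} 2 (1987).

\bibitem{HMST} Z. Hunter, A. Milojevi\'c, B. Sudakov and I. Tomon. $C_4$-free subgraphs of high degree with geometric applications. arXiv:2506.23942.

\bibitem{KS} C. Keller and S. Smorodinsky. Zarankiewicz's problem via $\eps$-$t$-nets. \emph{Proc. SoCG}, 2024.

\bibitem{KK} J. King and D. Kirkpatrick. Improved approximation for guarding simple galleries from the perimeter. \emph{Discrete Comput. Geom.} 46 (2011).

\bibitem{KPW} J. Koml\'os, J. Pach and G. Woeginger. Almost tight bounds for $\eps$-nets. \emph{Discrete Comput. Geom.} 7 (1992).

\bibitem{KOa} D. K\"uhn and D. Osthus. Every graph of sufficiently large average degree contains a $C_4$-free subgraph of large average degree. \emph{Combinatorica} 24 (2004).

\bibitem{KOb} D. K\"uhn and D. Osthus. Induced subdivisions in $K_{s,s}$-free graphs of large average degree. \emph{Combinatorica} 24 (2004).

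\bibitem{Mat} J. Matou\v{s}ek. \emph{Lectures on Discrete Geometry}. Springer, 2002.

\bibitem{MSW} J. Matou\v{s}ek, R. Seidel and E. Welzl. How to net a lot with little: small $\eps$-nets for disks and halfspaces. \emph{Proc. SoCG}, 1990.

\bibitem{PT} J. Pach and G. Tardos. Tight lower bounds for the size of epsilon-nets. \emph{J. Amer. Math. Soc.} 26 (2013).

\bibitem{PRS} L. Pyber, V. R\"odl and E. Szemer\'edi. Dense graphs without 3-regular subgraphs. \emph{J. Combin. Theory Ser. B} 63 (1995).

\bibitem{PR} E. Pyrga and S. Ray. New existence proofs for $\eps$-nets. \emph{Proc. SoCG}, 2008.

\bibitem{ST} D. Saxton and A. Thomason. Hypergraph containers. \emph{Invent. Math.} 201 (2015).

\bibitem{SSS} A. Scott, P. Seymour and S. Spirkl. Polynomial bounds for chromatic number. I. Excluding a biclique and an induced tree. \emph{J. Graph Theory} 102 (2023).

\bibitem{WS} A. Wiernik and M. Sharir. Planar realizations of nonlinear Davenport--Schinzel sequences by segments. \emph{Discrete Comput. Geom.} 3 (1988).

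\end{thebibliography}

\end{document}
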